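\documentclass[3p,authoryear,times,final]{elsarticle}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}
\def\ep{\epsilon}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\nil{\varnothing}

\begin{document}
\begin{frontmatter}

\title{Edge speeds and the supercritical phase of a planar quadratic contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nearest neighbor sexual reproduction model of Durrett and Gray on $\ZZ^2$. Particles die at rate 1, and a vacant site becomes occupied at rate $\lambda$ when its north and east neighbors are both occupied. Every finite population dies out, so the methods developed for the contact process do not apply, and the equilibrium has been understood only for large $\lambda$. We treat every $\lambda$ above the critical value $\lambda_e$ for the existence of a nontrivial stationary distribution. We show that edge speeds characterize $\lambda_e$, as Bessonov and Durrett suggested for planar systems: $\lambda>\lambda_e$ if and only if the front edge of an occupied diagonal strip is faster than its back edge. Throughout this phase we prove exponential convergence to equilibrium, exponential decay of correlations, and continuity of the density. The key observation is that the possible genealogies of particles form a lattice. Whether the density jumps at $\lambda_e$ itself remains open.
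\end{abstract}
\end{frontmatter}

\section{Introduction}

In the contact process, particles on $\ZZ^d$ die at rate 1 and give birth onto neighboring sites without the help of a partner. Its supercritical phase is well understood. In one dimension, the right edge of the process started from a half-line has an asymptotic speed. This speed is positive exactly above the critical value, and the convergence to equilibrium is then exponentially fast \citep{D80,DGr83}. In higher dimensions the block construction of \cite{BGr90} takes the place of the edge. See \cite{L99} for an account. Both arguments start from the fact that a finite population can live forever.

For a general attractive system in which the empty state is absorbing, one has to distinguish
\begin{itemize}
\item $\lambda_e$, above which there is a nontrivial stationary distribution, and
\item $\lambda_f\ge\lambda_e$, above which some finite population survives with positive probability.
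\end{itemize}
\cite{BG94} extended the block construction to $\lambda>\lambda_f$. Exponential decay in the subcritical phase was proved by \cite{H22} in discrete time and by \cite{BDM25} in continuous time. These results leave out the interval $(\lambda_e,\lambda_f)$, which Hartarsky calls the cooperative survival phase.

The basic example with such a phase is the quadratic contact process of \cite{DG85}, a continuous time relative of the automata of \cite{T80}. The state is $\xi_t:\ZZ^2\to\{0,1\}$, and the transitions at $x$ are
\begin{align*}
1\to0 &\quad\hbox{at rate 1},\\
0\to1 &\quad\hbox{at rate $\lambda$, provided that $\xi_t(x+e_1)=\xi_t(x+e_2)=1$}.
\end{align*}
A population never leaves a rectangle that contains it, so $\lambda_f=\infty$. Durrett and Gray used contours to show that $\lambda_e\le110$. They also showed that the process dies out from product measures of low density, for any $\lambda$, so there is no complete convergence theorem. Their work is unpublished, and is summarized by \cite{BD17}. \cite{C92} studied variants with more pairs of parents. The renormalization of \cite{BG91} and the contour bounds of \cite{SST22} apply to systems of this kind when deaths are rare. As far as we know, the equilibrium of the Durrett--Gray model has not been described outside this perturbative regime.

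On the basis of simulations, \cite{LGE07} related the critical values of a quadratic contact process to the speeds of planar interfaces. \cite{BD17} proved results in this direction for a model with large range, using the wave speeds of a limiting equation. They suggested that edge speeds characterize critical values for finite range planar systems as well. We will show that this is so for the Durrett--Gray model, and use it to describe the whole supercritical phase.

Let $\bar\xi_t$, $t\in\RR$, be the stationary process whose law $\nu$ is the upper invariant measure. Put $\rho(\lambda)=P(\bar\xi_0(0)=1)$, so that $\lambda_e=\inf\{\lambda:\rho(\lambda)>0\}$. All processes will be built from the same graphical representation. Call $\ell(x)=x_1+x_2$ the \emph{level} of $x$. Define $\xi^+_t$ by removing from $\bar\xi$, at time 0, all particles at negative levels. Define $\xi^-_t$ by removing all those at positive levels. Influence travels southwest, so both boundaries move toward lower levels. When $\rho(\lambda)>0$, their speeds are
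\begin{align*}
\alpha(\lambda)&=\sup\Big\{v>0:\ \sup_{x:\,\ell(x)\ge-vt}P\big(\xi^+_t(x)\ne\bar\xi_t(x)\big)\to0\hbox{ as }t\to\infty\Big\},\\
\beta(\lambda)&=\inf\Big\{v>0:\ \sup_{x:\,\ell(x)\le-vt}P\big(\xi^-_t(x)\ne\bar\xi_t(x)\big)\to0\hbox{ as }t\to\infty\Big\}.
\end{align*}
Thus equilibrium invades empty space at the front at speed $\alpha$, and is lost at the back at speed $\beta$. When $\rho(\lambda)=0$, set $\alpha=0$ and $\beta=\infty$.

\begin{theorem}\label{Speeds}
$\lambda>\lambda_e$ if and only if $\alpha(\lambda)>\beta(\lambda)$.
\end{theorem}

In the notation of \cite{BD17}, the condition is $c(\theta)+c(-\theta)>0$ for the diagonal direction $\theta$. For the systems with reflection symmetry in both axes considered there, such a condition says that one speed is positive.

Our second result says that the supercritical phase is sharp. Let $\xi^p_t$ start at time 0 from product measure with density $p$, independent of the graphical representation. In particular, $\xi^1_t$ starts from all 1's.

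\begin{theorem}\label{Exp}
Let $\lambda>\lambda_e$. There are constants $c,C>0$ and $p_0<1$ such that, for all $p\ge p_0$, $t\ge0$ and $x\in\ZZ^2$,
$$P\big(\xi^p_t(x)\ne\bar\xi_t(x)\big)\le Ce^{-ct}.$$
The same constants work for every larger birth rate.
\end{theorem}

Together with the result of Durrett and Gray on low densities, this shows that for every $\lambda>\lambda_e$ both $\delta_0$ and $\nu$ attract an interval of product measures. Theorem \ref{Exp} also rules out a second phase transition inside the active phase.

\begin{theorem}\label{Cons}
The function $\rho$ is continuous on $(\lambda_e,\infty)$. For each $\lambda>\lambda_e$ there are $c,C>0$ such that
\begin{enumerate}[(a)]
\item $|\mathrm{Cov}(\bar\xi_0(x),\bar\xi_0(y))|\le Ce^{-c\|x-y\|}$ for all $x,y$;
\item on the $L\times L$ torus, the process started from all 1's is alive at time $e^{cL}$ with probability tending to 1 as $L\to\infty$.
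\end{enumerate}
\end{theorem}

A particle has two parents, so its ancestry is a binary tree in space-time. Trees of this kind are the usual dual objects for attractive systems \citep{G86,SST22}. Our proofs have four ingredients.
\begin{enumerate}[(i)]
\item The pointwise maximum and minimum of two trees are again trees. This lets us splice trees with exponentially many branches, and plays the role that the crossing of paths plays in one dimension.
\item If the process survives, then the fastest trees cannot be much slower than the slowest ones. Otherwise we could steer a branch of any tree into a vacant region. This is an eroder argument in the spirit of \cite{T80} and \cite{BG91}.
\item A sharp threshold theorem on a torus, used as in \cite{BR06} and \cite{vdB11}, makes such trees very likely. A change of time scale then separates their speeds.
\item A block construction joins the trees along a Lipschitz surface of good blocks \citep{DDGHS10}.
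\end{enumerate}

We do not settle the question, discussed by \cite{BD17}, of whether the transition at $\lambda_e$ is discontinuous. Theorem \ref{Cons} shows only that $\rho$ can jump nowhere else. The following also remains open.

\begin{conjecture}
If $\lambda>\lambda_e$, every translation invariant stationary distribution is a convex combination of $\delta_0$ and $\nu$.
\end{conjecture}

\noindent
Steps (ii) and (iii) use independence and reflection symmetry, and a general stationary distribution supplies neither.

\section{Genealogical Trees}

Each site carries independent Poisson processes on $\RR$ of \emph{birth marks}, with rate $\lambda$, and \emph{death marks}, with rate $\kappa$. We write $P_{\lambda,\kappa}$ for their law. The death rate is $\kappa=1$ except in Section \ref{Sharp}, and $P_\lambda=P_{\lambda,1}$. A death mark empties its site. A birth mark at $x$ fills $x$ if $x+e_1$ and $x+e_2$ are occupied. An event is \emph{increasing} if it is preserved by adding birth marks and by deleting death marks. Harris' inequality applies to such events.

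The process $\bar\xi$ is the decreasing limit, as $s\to-\infty$, of the process started from all 1's at time $s$. It is a translation equivariant function of the marks, so it is mixing in space and in time.

A \emph{word} $w$ is a finite sequence of 1's and 2's. Let $|w|$ be its length and let $e(w)=\sum_ie_{w_i}$. Put $h(x)=x_1-x_2$ and $h(w)=h(e(w))$. A \emph{tree of depth $n\le\infty$ at $x$} is a family of times $(T_w)_{|w|\le n}$ such that, whenever $|w|<n$,
\begin{itemize}
\item $T_{w1}=T_{w2}\le T_w$, and
\item the site $x+e(w)$ has a birth mark at time $T_{w1}$ and no death mark in $[T_{w1},T_w]$.
\end{itemize}
Its \emph{vertices} are the points $(x+e(w),T_w)$, and its \emph{root} is $(x,T_\nil)$. The descendants of a vertex form a tree rooted at that vertex. The tree \emph{crosses time $s$} at the site $x+e(w)$ if $T_{w1}<s\le T_w$.

Almost surely, the times along every branch of an infinite tree tend to $-\infty$. Following actual births backward, or the vertices of a tree forward, gives two facts.
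\begin{enumerate}[(T1)]
\item $\bar\xi_t(x)=1$ if and only if $(x,t)$ is the root of an infinite tree.
\item Start the process at time 0 from a set $A$. If $(x,t)$ is the root of an infinite tree that crosses time 0 only at sites of $A$, then $x$ is occupied at time $t$. The converse holds when $A\subset\bar\xi_0$.
\end{enumerate}

\begin{lemma}\label{Lattice}
If $T$ and $T'$ are trees of depth $n$ at $x$, so are their pointwise maximum $T\vee T'$ and minimum $T\wedge T'$.
\end{lemma}

\begin{proof}
Fix $w$ with $|w|<n$. At the site $x+e(w)$, each of the intervals $[T_{w1},T_w]$ and $[T'_{w1},T'_w]$ begins with a birth mark and contains no death mark. The corresponding interval for $T\vee T'$ is contained in the one with the larger right endpoint. The interval for $T\wedge T'$ is contained in the one with the smaller left endpoint. Both begin with a birth mark.
\end{proof}

\begin{lemma}\label{Splice}
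Let $V$ and $V'$ be trees at $x$ of depth $N$, where $n\le N\le\infty$. Suppose that
$$V_\nil\le t\le V'_\nil\qquad\hbox{and}\qquad V_w\ge V'_w\quad\hbox{whenever }|w|=n.$$
If $(x,t)$ is the root of a tree of depth $n$, then it is the root of a tree of depth $N$ that agrees with $V$ from depth $n$ on. The same holds with $V'$ in place of $V$.
\end{lemma}

\begin{proof}
Let $T$ be the given tree. Up to depth $n$, the tree $(T\wedge V')\vee V$ has root time $t$ and equals $V$ at depth $n$. Continue it by $V$. For the second claim use $(T\vee V)\wedge V'$.
\end{proof}

We also need crude bounds on the speed of a branch. Given $(x,t)$, put $\sigma_\nil=t$, and let $\sigma_{w1}=\sigma_{w2}$ be the time of the last death mark at $x+e(w)$ before $\sigma_w$. By induction, every tree at $x$ with $T_\nil\ge t$ has $T_w\ge\sigma_w$.

\begin{lemma}\label{Crude}
(a) For $r\ge0$, we have $P_\lambda(\sigma_w\le t-3|w|-r\hbox{ for some }w)\le10e^{-r/2}$.

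(b) The probability that some tree rooted in $[0,n)^3$ has $T_\nil-T_w\le n/(2\lambda)$ for the word $w=1\cdots1$ of length $n$ tends to 0 as $n\to\infty$.
\end{lemma}

\begin{proof}
The sites along a word are distinct, so $t-\sigma_w$ is a sum of $|w|$ independent rate 1 exponentials. Hence $Ee^{(t-\sigma_w)/2}=2^{|w|}$, and the probability in (a) is at most $e^{-r/2}\sum_k(4e^{-3/2})^k\le10e^{-r/2}$.

For (b), round the root time up to an integer, and step back to the last birth mark at each site. This bounds $T_\nil-T_w+1$ from below by a sum of $n$ independent rate $\lambda$ exponentials. Now use a large deviations bound and a union bound over the $O(n^3)$ starting points.
\end{proof}

In what follows, $\delta$ is the reciprocal of a large integer and $n$ is a multiple of $1/\delta$. We call a tree of depth $3n$
\begin{itemize}
\item \emph{$(\pm,u)$-fast} if $T_\nil-T_w\le un$ for all $w$ with $|w|=n$ and $\pm h(w)\ge\delta n$;
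\item \emph{$(\pm,u)$-slow} if $T_\nil-T_w\ge un$ for all such $w$.
\end{itemize}
Let $F_n(u,r)$ be the event that a $(+,u)$-fast tree is rooted in the space-time cube $[0,r)^3$. Let $S_n(u,r)$ be the same event for a $(+,u)$-slow tree. Both are increasing. By reflection in the diagonal, changing $+$ to $-$ does not change their probabilities.

\section{A Criterion for Extinction}

If there are no fast trees, then every tree has a slow branch. If there are no slow trees, then every tree has a fast branch. When both kinds of branch are available, we can aim at a distant target.

\begin{lemma}\label{Steer}
Given $\ep\in(0,1]$ and $\delta$, there are $\eta>0$ and $n_0$ with the following property. If, for some $n\ge n_0$ and $u\in[0,5]$,
$$P_\lambda\big(F_n(u+2\ep,n)\big)\le\eta\qquad\hbox{and}\qquad P_\lambda\big(S_n(u,n)\big)\le\eta,$$
then $\rho(\lambda)=0$.
\end{lemma}

\begin{proof}
Put $\theta=\min(\ep,\delta)$. A \emph{block} is a translate of $[0,n)^3$ by a vector of $n\ZZ^3$. For a block $Q$, let $J(Q)$ be the least integer $j\ge0$ such that $T_\nil-T_w\le(5+j)n$ for every tree rooted in $Q$ and every $w$ of length $n$. By Lemma \ref{Crude}, $P(J\ge j)\le10n^2e^{-jn/2}$ for $j\ge1$.

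Let $Z(Q)=J(Q)+1$ if a $(\pm,u+2\ep)$-fast tree or a $(\pm,u)$-slow tree is rooted in $Q$, for either sign. Otherwise let $Z(Q)=J(Q)$. Then $Z(Q)$ is increasing in the marks, and for $n$ large
\begin{equation}\label{Ztail}
P(Z(Q)\ge z)\le(5\eta)^z,\qquad z=0,1,2,\ldots
\end{equation}
If $Q$ meets level $\ell$, then $Z(Q)$ depends only on marks at levels in $(\ell-2n,\ell+5n)$.

\smallskip\noindent\emph{Step 1. A Peierls estimate.}
A \emph{chain of length $j$ from level $\ell$} consists of blocks $Q_0,\ldots,Q_{j-1}$ and integers $z_0,\ldots,z_{j-1}\ge0$ such that
\begin{itemize}
\item $Q_i$ meets level $\ell+in$, and $Z(Q_i)\ge z_i$;
\item $Q_{i+1}=Q_i+n(k_1,k_2,-k_3)$, with $k_1,k_2\in\{0,1\}$ and $0\le k_3\le5+z_i$.
\end{itemize}
It is \emph{heavy} if $\sum_iz_i\ge\theta j/32$. For a fixed sequence of blocks, the variables $Z(Q_i)$ with $i$ in one residue class mod 7 are independent. By \eqref{Ztail}, the probability that $Z(Q_i)\ge z_i$ for all $i$ is at most $\prod_i(5\eta)^{z_i/7}$. There are at most $24(1+z_i)$ choices for $Q_{i+1}$. So, for a given $\ell$ and $Q_0$, the probability that there is a heavy chain is at most
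\begin{equation}\label{Peierls}
(5\eta)^{\theta j/448}\Big(24\sum_{z\ge0}(1+z)(5\eta)^{z/14}\Big)^j\le e^{-j},
\end{equation}
once $\eta$ is small in terms of $\theta$.

\smallskip\noindent\emph{Step 2. Steering.}
Give a point $(y,s)$ the coordinates
$$X=h(y)/n,\qquad Y=\big(s+(u+\ep)\ell(y)\big)/n,$$
and let $d=\max(|X|,|Y|)$. Given an infinite tree, we choose a branch $n$ letters at a time.

Suppose that the current vertex lies in a block with $Z=0$, and pick either sign. The subtree at this vertex is not $(\pm,u+2\ep)$-fast. So some word of length $n$ changes $X$ by at least $\delta$ in the chosen direction and decreases $Y$ by at least $\ep$. The subtree is not $(\pm,u)$-slow either. So some word does the same to $X$ and increases $Y$ by at least $\ep$. We can therefore move both coordinates toward 0, each by an amount between $\theta$ and 6.

In a block with $Z\ge1$ take any word. It changes each coordinate by at most $6+Z$. If $d_i$ and $Z_i$ are the values at stage $i$, then in both cases $d_{i+1}\le\max(d_i-\theta,6)+8Z_i$. Hence
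\begin{equation}\label{Drift}
d_j\le\max(d_0-\theta j,6)+8\sum_{i<j}Z_i.
\end{equation}
The blocks visited, with $z_i=Z_i$, form a chain.

\smallskip\noindent\emph{Step 3. A vacant region that grows.}
Let $D_j$ be the set of points at level $-jn$ with $d\le\theta j/2$. Let $E_j$ be the event that no heavy chain of length $j$ from level $-2jn$ starts in a block meeting $D_{2j}$. This event is decreasing. By \eqref{Peierls}, $P(E_j^c)\le Cj^2e^{-j}$.

If $j\ge24/\theta$ and $E_j$ occurs, then \eqref{Drift} shows that every infinite tree rooted in $D_{2j}$ has a vertex in $D_j$. Choose $M\ge24/\theta$ so large that $E=\bigcap_{i\ge0}E_{2^iM}$ has positive probability. Let $H$ be the event that no point of the bounded set $D_M$ is the root of a tree of depth 1. It is decreasing and has positive probability. By Harris' inequality, $P(E\cap H)>0$.

On $E\cap H$, no infinite tree is rooted in any of the sets $D_{2^iM}$. These sets contain arbitrarily long time intervals at single sites. By (T1) and translation invariance,
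$$P\big(\bar\xi_t(0)=0\hbox{ for all }t\in[0,L]\big)\ge P(E\cap H)\quad\hbox{for every }L.$$
Since $t\mapsto\bar\xi_t(0)$ is ergodic, $\rho(\lambda)=0$.
\end{proof}

\section{Fast and Slow Trees}\label{Sharp}

Lemma \ref{Steer} produces trees with probability bounded below. In this section we raise that probability to nearly 1, at the cost of a small change in the rates. We use the following form of the theorem of \cite{FK96}, which is proved by \cite{BR06}.

\begin{enumerate}[(FK)]
\item Fix $0<q_-<p_-<1/e$, $0<p_+<q_+<1/e$ and $\eta>0$. Let $E\subset\{-,0,+\}^M$ be increasing and invariant under a transitive group of permutations. Suppose that $E$ has probability more than $\eta$ when the coordinates are i.i.d.\ and equal $\pm$ with probability $p_\pm$. If $M$ is large enough in terms of the fixed parameters, then $E$ has probability more than $1-\eta$ when they equal $\pm$ with probability $q_\pm$.
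\end{enumerate}

To apply it we must discretize time. The next lemma will bring us back to continuous time.

\begin{lemma}\label{Holley}
Let $I\subset\ZZ$ be a finite interval. Let $(B_i,D_i)_{i\in I}$ be independent Bernoulli variables, with $P(B_i=1)=r$ and $P(D_i=1)=s$. Let $(B'_i,D'_i)_{i\in I}$ be a second such family, with parameters $r'$ and $s'$. Suppose that all four parameters lie in $(0,1)$ and
\begin{equation}\label{Odds}
\frac{r}{1-r}\,(1-s)^{-3}\le\frac{r'}{1-r'},\qquad \frac{s'}{1-s'}\,(1-r')^{-3}\le\frac{s}{1-s}.
\end{equation}
Then the two families can be coupled so that
\begin{enumerate}[(i)]
\item if $B_i=1$, then $B'_i=1$ and $D'_k=0$ for all $k\in I\cap[i-2,i]$;
\item if $D'_k=1$, then $D_k=1$ and $B_k=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(f,g)\in\{0,1\}^I\times\{0,1\}^I$ \emph{compatible} if $f_ig_k=0$ whenever $i-2\le k\le i$. With products restricted to $I$, set
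$$f_i=B_i,\quad g_k=D_k\prod_{i=k}^{k+2}(1-B_i),\qquad f'_i=B'_i\prod_{k=i-2}^{i}(1-D'_k),\quad g'_k=D'_k.$$
The laws of $(f,g)$ and $(f',g')$ each charge exactly the compatible pairs. This set is connected under single flips and contains the pair $f\equiv1$, $g\equiv0$.

Condition on all coordinates but one, and suppose that a 1 is allowed there. The odds for $f_i=1$ are at most $\frac r{1-r}(1-s)^{-3}$, while those for $f'_i=1$ equal $\frac{r'}{1-r'}$. The odds for $g_k=1$ equal $\frac s{1-s}$, while those for $g'_k=1$ are at most $\frac{s'}{1-s'}(1-r')^{-3}$.

Suppose that $f\le f'$ and $g\ge g'$ on the other coordinates. Then $f'_i=1$ is allowed whenever $f_i=1$ is, and $g_k=1$ is allowed whenever $g'_k=1$ is. By \eqref{Odds} and Holley's theorem \citep[Theorem 4.8]{GHM01}, there is a coupling with $f\le f'$ and $g\ge g'$. This gives (i) and (ii).
\end{proof}

\begin{lemma}\label{Amplify}
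Fix $\lambda_0,\ep,\eta>0$, $\gamma\in(0,1)$ and $\delta$. Put $\lambda_1=(1+\gamma)\lambda_0$ and $\kappa_1=1-\gamma$. As $n\to\infty$, uniformly in $u$,
\begin{align*}
P_{\lambda_0}\big(F_n(u,n)\big)\ge\eta\quad&\hbox{implies}\quad P_{\lambda_1,\kappa_1}\big(F_n(u+\ep,\delta n)\big)\ge1-o(1),\\
P_{\lambda_0}\big(S_n(u,n)\big)\ge\eta\quad&\hbox{implies}\quad P_{\lambda_1,\kappa_1}\big(S_n(u-\ep,\delta n)\big)\ge1-o(1).
\end{align*}
\end{lemma}

\begin{proof}
We prove the first statement. The second is obtained by reversing the inequalities that define a fast tree. Fix a small $\tau\le\min(\ep/3,1/8)$, not depending on $n$.

\smallskip\noindent\emph{Step 1. Discrete trees.}
Consider configurations of signs $-,0,+$ on the \emph{cells} $(x,j)\in\ZZ^2\times\ZZ$. A \emph{discrete tree} at $x$ is a family of integers $(J_w)$ with $J_{w1}=J_{w2}\le J_w$ such that, at the site $x+e(w)$, the cell $J_{w1}$ is $+$ and no cell strictly between $J_{w1}$ and $J_w$ is $-$. Call a discrete tree of depth $3n$ \emph{admissible} if
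\begin{itemize}
\item $\tau(J_\nil-J_w)\le12n$ for all $w$, and
\item $\tau(J_\nil-J_w)\le un+\tau$ whenever $|w|=n$ and $h(w)\ge\delta n$.
\end{itemize}

Under $P_{\lambda_0}$, make $(x,j)$ a $+$ if $x$ has a birth mark in $[j\tau,(j+1)\tau)$. Make it a $-$ if there is a death mark in this interval and no birth mark. The signs are i.i.d., with $p_+=1-e^{-\lambda_0\tau}$ and $p_-=e^{-\lambda_0\tau}(1-e^{-\tau})$. A tree $T$ gives the discrete tree $J_w=\lfloor T_w/\tau\rfloor$. By Lemma \ref{Crude}(a), for large $n$ there is probability more than $\eta/2$ that an admissible tree has its root in $[0,n)^2\times[0,n/\tau)$.

\smallskip\noindent\emph{Step 2. The torus.}
Make the signs periodic, with period $10n$ in each space direction and $\lceil30n/\tau\rceil$ in time. This does not change the probability of an admissible tree rooted in the box above, or in a smaller box. The event that an admissible tree is rooted somewhere is increasing and invariant under all translations of the torus. Put
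$$q_+=(1+\gamma/2)\lambda_0\tau,\qquad q_-=(1-\gamma/2)\tau.$$
For small $\tau$ we have $q_+>p_+$ and $q_-<p_-$. By (FK), the event has probability $1-o(1)$ under $(q_-,q_+)$.

Let $R$ be the box of cells $(x,j)$ with $x\in[0,\delta n)^2$ and $\delta n/4\le j\tau\le\delta n/2$. The torus is covered by $m$ translates of $R$, where $m$ is bounded in $n$. By Harris' inequality, the probability of no admissible tree rooted in $R$, raised to the power $m$, is at most the probability of none on the torus. So there is an admissible tree rooted in $R$ with probability $1-o(1)$. The same is then true for i.i.d.\ signs on $\ZZ^3$ with parameters $q_\pm$.

\smallskip\noindent\emph{Step 3. Back to continuous time.}
Represent these signs by independent Bernoulli variables with parameters $r=q_+$ and $s=q_-/(1-q_+)$. A cell is $+$ if $B=1$, and is $-$ if $B=0$ and $D=1$. Let
$$I(y,i)=\big[(i-\ell(y))\tau,\ (i+1-\ell(y))\tau\big).$$
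Under $P_{\lambda_1,\kappa_1}$, let $B'_i$ indicate that $y$ has a birth mark in $I(y,i)$. Let $D'_k$ indicate that $y$ has a death mark in $I(y,k+2)$. The parameters are $r'=1-e^{-\lambda_1\tau}$ and $s'=1-e^{-\kappa_1\tau}$, so \eqref{Odds} holds for small $\tau$. Apply Lemma \ref{Holley} independently at each relevant site, on an interval that contains all relevant cells with two to spare at each end.

Suppose that at $y$ the cell $i\le j$ is $+$ and that no cell strictly between $i$ and $j$ is $-$. Then $B'_i=1$ and $D'_k=0$ for $i-2\le k\le j-1$. So $y$ has a birth mark in $I(y,i)$ and no death mark in $I(y,i)\cup\cdots\cup I(y,j+1)$.

Given a discrete tree at $x$, choose $T_\nil\in I(x,J_\nil+1)$. Let $T_{w1}=T_{w2}$ be a birth mark at $x+e(w)$ in $I(x+e(w),J_{w1})$. Since $I(y,i)=I(y+e_k,i+1)$ for $k=1,2$, we have $T_w\in I(x+e(w),J_w+1)$ for all $w$. It follows that $T$ is a tree. For $|w|=n$,
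$$\big|\,T_\nil-T_w-\tau(J_\nil-J_w)-\tau n\,\big|\le\tau.$$
An admissible tree rooted in $R$ therefore gives a $(+,u+\ep)$-fast tree rooted in $[0,\delta n)^3$.
\end{proof}

We can now separate the two speeds.

\begin{lemma}\label{Gap}
Let $\lambda>\lambda_e$. There is $\Delta>0$ with the following property. For every $\delta$, every $\eta>0$ and all large $n$, there are numbers $0<a\le b-\Delta$ such that
\begin{equation}\label{Crit}
P_\lambda\big(F_n(a,\delta n)\big)>1-\eta\qquad\hbox{and}\qquad P_\lambda\big(S_n(b,\delta n)\big)>1-\eta.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\lambda_0\in(\lambda_e,\lambda)$. Take $\gamma$ so small that $c_1=\lambda_1/\lambda$ is less than $c_2=\kappa_1$, in the notation of Lemma \ref{Amplify}. Put
$$\Delta=(c_2-c_1)/(8\lambda_0),\qquad \ep=\min(\Delta/5,1).$$
Let $\eta_0<\rho(\lambda_0)/2$ be small enough to serve in Lemma \ref{Steer}.

The function $v\mapsto P_{\lambda_0}(F_n(v,n))$ is nondecreasing. For large $n$, Lemma \ref{Crude}(b) shows that it is at most $\eta_0$ at $v=1/(2\lambda_0)$. By (T1) and Lemma \ref{Crude}(a), it exceeds $\eta_0$ at $v=5$. So there is $u\in[1/(4\lambda_0),5]$ with
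$$P_{\lambda_0}\big(F_n(u+2\ep,n)\big)\le\eta_0<P_{\lambda_0}\big(F_n(u+3\ep,n)\big).$$
Since $\rho(\lambda_0)>0$, Lemma \ref{Steer} gives $P_{\lambda_0}(S_n(u,n))>\eta_0$. By Lemma \ref{Amplify}, both $F_n(u+4\ep,\delta n)$ and $S_n(u-\ep,\delta n)$ have probability $1-o(1)$ under $P_{\lambda_1,\kappa_1}$.

Multiply all times by a constant $c\in[c_1,c_2]$. The rates become $\lambda_1/c\le\lambda$ and $\kappa_1/c\ge1$. A $(+,v)$-fast or slow tree becomes $(+,cv)$-fast or slow. Its root stays in $[0,\delta n)^3$, because $c<1$. Use $c_1$ for the fast trees and $c_2$ for the slow trees. By monotonicity, \eqref{Crit} holds with $a=c_1(u+4\ep)$ and $b=c_2(u-\ep)$. Finally, $b-a\ge(c_2-c_1)u-5\ep\ge\Delta$.
\end{proof}

\section{Block Construction}

We next show that \eqref{Crit} at one scale yields infinite trees that follow a plane. To handle product initial measures, we let each site independently carry an \emph{extra death mark} at time 0, with probability $1-p$.

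\begin{lemma}\label{Block}
Given $\Delta>0$, there are $\delta$, $\eta>0$ and $n_1$ with the following property. Suppose that \eqref{Crit} holds for some $\lambda$, some $n\ge n_1$ and some $0<a\le b-\Delta$. Then there are $p_0<1$ and an open interval $U\subset(0,\infty)$ such that the following is true for each $u\in U$ and $\zeta>0$. For all $x$, $t$, $N$ and $p\ge p_0$, with probability at least $1-Ce^{-cN}$ there is an infinite tree $T$ at $x$ that avoids the extra death marks and satisfies
\begin{equation}\label{Plane}
\big|\,T_w-(t-u|w|)\,\big|\le\zeta N\qquad\hbox{for all }|w|\le N.
\end{equation}
The constants $c,C>0$ do not depend on $x$, $t$, $N$ or $p$. In particular, $\rho(\lambda)>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Crude}(a), \eqref{Crit} forces $b\le4$ when $n$ is large, so we may assume $\Delta\le4$. Take $\delta\le\Delta/160$, and put $a'=a+\Delta/4$ and $b'=b-\Delta/4$. Call a point $(x,t)$ \emph{good} if there are trees $V,V'$ of depth $2n$ at $x$, with all their times in $[t-8n,t+n]$, such that
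\begin{equation}\label{Good}
t-n\le V_\nil\le t\le V'_\nil,\qquad V_w\ge t-a'n\quad\hbox{and}\quad V'_w\le t-b'n\quad\hbox{whenever }|w|=n.
\end{equation}

\smallskip\noindent\emph{Step 1. Good points are typical.}
Tile space-time by translates of $[0,\delta n)^3$. Suppose that, within distance $20n$ of $(x,t)$,
\begin{itemize}
\item each tile contains the roots of a $(+,a)$-fast, a $(-,a)$-fast, a $(+,b)$-slow and a $(-,b)$-slow tree;
\item every tree rooted there satisfies $T_w\ge T_\nil-3|w|-2\delta n$ for all $w$.
\end{itemize}
We claim that $(x,t)$ is good.

Choose a tile whose sites $y$ satisfy $x-y\in[8\delta n,10\delta n]\times[0,2\delta n]$ and whose times lie in $[t-2\delta n,t]$. Let $T$ be a $(+,a)$-fast tree rooted in it. Choose a word $w_0$ leading from the site of its root to $x$. Then $k=|w_0|\in[8\delta n,12\delta n]$ and $h(w_0)\ge6\delta n$. The times $V^+_w=T_{w_0w}$, $|w|\le2n$, form a tree at $x$, with $V^+_\nil\in[t-40\delta n,t]$.

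For $|w|=n$, let $\hat w$ consist of the first $n-12\delta n$ letters of $w$, and let $w'$ consist of the first $n-k$ letters. If $h(\hat w)\ge0$, then $h(w_0w')\ge6\delta n-4\delta n\ge\delta n$. Since $|w_0w'|=n$,
$$V^+_w\ge T_{w_0w'}-3k-2\delta n\ge T_\nil-an-38\delta n\ge t-a'n.$$
The reflected construction gives a tree $V^-$ with the same bound when $h(\hat w)\le0$. By Lemma \ref{Lattice}, we may take $V=V^+\vee V^-$.

For $V'$, use slow trees rooted in tiles whose times lie in $[t+38\delta n,t+40\delta n]$. Their subtrees at $x$ have root time at least $t$. On the corresponding half of the words of length $n$, their times are at most $t+40\delta n-bn\le t-b'n$. Let $V'$ be the minimum of the two subtrees. All times of $V$ and $V'$ lie in $[t-6n-40\delta n,\,t+40\delta n]$, which proves the claim.

The second condition above fails with probability $O(n^3e^{-\delta n/2})$, by Lemma \ref{Crude}(a) applied at integer times. So for any fixed $A$, all points of a region of diameter $An$ are good with probability as close to 1 as we like, once $\eta$ is small and $n_1$ is large. For the given $n$, this remains true with the extra death marks if $p_0$ is close enough to 1.

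\smallskip\noindent\emph{Step 2. A surface of good points.}
Let $U=(a'+\Delta/8,\,b'-\Delta/8)$ and fix $u\in U$. By translation, we may assume that the point $(x,t)$ in \eqref{Plane} is the origin, with the extra marks at some other time. Give a point $(y,s)$ the \emph{height} $s+u\ell(y)$. Put $H=10n$ and $K=\lceil80/\Delta\rceil$.

Declare $(i,k)\in\ZZ^2\times\ZZ$ \emph{open} if every point with $y\in Kn(i+[0,1)^2)$ and height within $3H$ of $kH$ is good. The open sites form a finitely dependent field, with a range that is bounded by an absolute constant. By Step 1 and \cite{LSS97}, we can choose $\eta$, $n_1$ and $p_0$ so that this field dominates independent site percolation with parameter above $35/36$.

For such percolation on $\ZZ^3$, \citet[Theorem 1]{DDGHS10} construct a random function $G:\ZZ^2\to\{1,2,\ldots\}$ such that
\begin{itemize}
\item every site $(i,G(i))$ is open,
\item $|G(i)-G(j)|\le1$ when $i$ and $j$ are neighbors, and
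\item $P(G(i)>k)\le Ce^{-ck}$ for all $i$ and $k$.
\end{itemize}
Let $\Phi$ be the bilinear interpolation of the values $\Phi(Kni)=HG(i)$. It differs from $HG(i)$ by at most $2H$ on the square indexed by $i$. Along a word of length $n$ it changes by at most $H/K\le\Delta n/8$. Let $\Sigma$ be the set of points $(y,s)$ whose height is within $H$ of $\Phi(y)$. Every point of $\Sigma$ is good.

\smallskip\noindent\emph{Step 3. Following the surface.}
Suppose that $(y,s)\in\Sigma$ is the root of a tree of depth $n$, and let $V,V'$ be as in \eqref{Good}. By Lemma \ref{Splice}, $(y,s)$ is the root of a tree of depth $2n$ that agrees from depth $n$ on with whichever of $V$ and $V'$ we choose.

The vertices of $V$ at depth $n$ are higher than $(y,s)$, by an amount in $[\Delta n/8,4n]$. Those of $V'$ are lower, by an amount in $[\Delta n/8,8n]$. Choose $V$ if the height of $(y,s)$ is at most $\Phi(y)$, and $V'$ otherwise. Then all vertices at depth $n$ lie in $\Sigma$. Each of them is again the root of a tree of depth $n$. Repeating the step, we obtain an infinite tree whose vertices at depths $0,n,2n,\ldots$ lie in $\Sigma$.

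To start, apply \eqref{Good} at the point $(0,\Phi(0))$. The root of $V$ lies in $\Sigma$, so it is the root of such an infinite tree $T$. Times are monotone along branches, so for $|w|\le N$,
$$\big|T_w+u|w|\big|\le H+4n+\max\{\Phi(y):\|y\|_1\le N+n\}.$$
By a union bound, the right side exceeds $\zeta N$ with probability at most $Ce^{-cN}$. This proves \eqref{Plane}. By (T1), the origin is occupied in $\bar\xi$ from time $T_\nil$ until its next death mark, so $\rho(\lambda)>0$.
\end{proof}

\section{Proofs of Theorems \ref{Speeds}, \ref{Exp} and \ref{Cons}}

By Lemma \ref{Gap}, the conclusion of Lemma \ref{Block} holds for every $\lambda>\lambda_e$. For such $\lambda$, fix $u_1<u_2$ in $U$. Given $(x,t)$, apply \eqref{Plane} with slope $u_1$ at time $t-\zeta N$, and with slope $u_2$ at time $t+\zeta N$. With probability at least $1-Ce^{-cN}$, we get infinite trees $V,V'$ at $x$ such that
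\begin{equation}\label{Pair}
V_\nil\le t\le V'_\nil,\qquad V_w\ge t-(u_1+2\zeta)N\quad\hbox{and}\quad V'_w\le t-(u_2-2\zeta)N\quad\hbox{whenever }|w|=N.
\end{equation}

\subsection{Edge speeds}

\begin{proof}[Proof of Theorem \ref{Speeds}]
Suppose first that $\lambda>\lambda_e$, and use no extra death marks. Let $v<1/u_1$, $\ell(x)\ge-vt$ and $N=\lceil vt\rceil$. If $\zeta$ is small and $t$ is large, then \eqref{Pair} gives $V_w>0$ for $|w|=N$. Suppose that $\bar\xi_t(x)=1$, and let $T$ be an infinite tree rooted at $(x,t)$. Then $T\vee V$ is an infinite tree with the same root. It crosses time 0 only at levels at least $\ell(x)+N\ge0$. By (T1) and (T2), $\xi^+_t(x)=1$. Since $\xi^+_t\le\bar\xi_t$, we conclude that $\alpha\ge1/u_1$.

Similarly, let $v>1/u_2$, $\ell(x)\le-vt$ and $N=\lfloor vt\rfloor$. Then $V'_w<0$ for $|w|=N$, so $T\wedge V'$ crosses time 0 only at levels at most 0. Hence $\beta\le1/u_2<\alpha$.

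Conversely, suppose that $\alpha>\beta$, so that $\rho(\lambda)>0$. Choose $\beta<v_2<v_1<\alpha$ and $1/v_1<a<b<1/v_2$. Let $\delta,\eta,n_1$ be given by Lemma \ref{Block} for $\Delta=b-a$. By ergodicity, there is $m$ such that a given site is occupied in $\bar\xi$ at one of $m$ consecutive integer times with probability more than $1-\eta/2$.

Take $x$ at level $-n$, and consider the first $m$ integer times $t\ge n/v_1$. For large $n$, the definition of $\alpha$ shows that $\xi^+_t(x)=1$ at one of these times with probability more than $1-\eta$. By (T2), such a point is the root of an infinite tree with $T_w\ge0$ for $|w|=n$. For large $n$, this tree is $(+,a)$-fast.

Next take $x$ at level $1-n$, and consider the last $m$ integer times $t\le(n-1)/v_2$. The same argument, applied to $\xi^-$, gives an infinite tree with $T_w<0$ for $|w|=n$. For large $n$, this tree is $(+,b)$-slow. By translation invariance, \eqref{Crit} holds for some $n\ge n_1$.

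Each event in \eqref{Crit} is an increasing union of events that depend on the marks in a bounded region. Its probability is therefore lower semicontinuous in $\lambda$, and \eqref{Crit} also holds at some $\lambda'<\lambda$. By Lemma \ref{Block}, $\rho(\lambda')>0$. Hence $\lambda>\lambda_e$.
\end{proof}

\subsection{Convergence to equilibrium}

\begin{proof}[Proof of Theorem \ref{Exp}]
Put the extra death marks at the sites that are vacant in $\xi^p_0$. Take $N=\lfloor t/4\rfloor$ and $\zeta=(u_2-u_1)/4$. Outside an event of probability $Ce^{-ct}$, two things happen. First, there are trees as in \eqref{Pair} that avoid the extra marks, and they satisfy $V_w\ge V'_w$ for $|w|=N$. Second, by Lemma \ref{Crude}(a), the times $\sigma_w$ defined from $(x,t)$ are positive for $|w|=N$.

If $\xi^1_t(x)=0$, then $\xi^p_t(x)=\bar\xi_t(x)=0$. Suppose instead that $\xi^1_t(x)=1$, and follow the actual births backward. Every particle met before depth $N$ sits at a site that had an earlier death mark at a positive time, so it was born after time 0. We obtain a tree of depth $N$ rooted at $(x,t)$, all of whose times are positive. It too avoids the extra marks.

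By Lemma \ref{Splice}, applied with the extra marks included, $(x,t)$ is the root of an infinite tree that crosses time 0 only at sites occupied in $\xi^p_0$. By (T1) and (T2), $\bar\xi_t(x)=\xi^p_t(x)=1$.

The existence of $V$ and $V'$ is an increasing event, and the $\sigma_w$ depend only on death marks. So the bound holds with the same constants for all larger birth rates.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{Cons}]
For fixed $t$, the probability $P_\lambda(\xi^1_t(0)=1)$ is continuous in $\lambda$. By Theorem \ref{Exp}, it converges to $\rho(\lambda)$ uniformly on $[\lambda',\infty)$ for each $\lambda'>\lambda_e$. Hence $\rho$ is continuous on $(\lambda_e,\infty)$.

For the rest we use the standard bound on the speed of propagation. There is $A=A(\lambda)$ such that, outside an event of probability $Ce^{-t}$, the value of $\xi^1_t(x)$ is determined by the marks within distance $At$ of $x$. Take $t=\|x-y\|/(3A)$ in Theorem \ref{Exp}. Then $\bar\xi_t(x)$ and $\bar\xi_t(y)$ agree with two independent variables, outside an event of probability $Ce^{-c\|x-y\|}$. This proves (a).

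For (b), let $s=L/(8A)$. Let $\xi^{(k)}$ be the process on the torus started from all 1's at time $ks$. By the propagation bound and Theorem \ref{Exp}, $\xi^{(k-1)}$ and $\xi^{(k)}$ agree everywhere at time $(k+1)s$, outside an event of probability $CL^2e^{-c'L}$. Two processes that agree at one time agree forever after. So, by induction,
$$P\big(\xi^{(0)}_{(k+1)s}\ne\xi^{(k)}_{(k+1)s}\big)\le CkL^2e^{-c'L}.$$
Take $k=\lceil e^{c'L/2}\rceil$, so that the right side tends to 0. On any fixed box, the law of $\xi^{(k)}_{(k+1)s}$ converges to $\nu$ as $L\to\infty$. Since $\nu$ is ergodic and $\rho(\lambda)>0$, a large box contains a particle with $\nu$-probability close to 1. Hence $\xi^{(0)}$ is alive at time $(k+1)s$ with probability tending to 1.
\end{proof}

\begin{thebibliography}{99}

\bibitem[B\'erard et~al.(2025)]{BDM25}
B\'erard, J., Dembin, B., Mar\^ech\'e, L., 2025. Sharpness for monotone absorbing interacting particle systems. arXiv:2510.11424.

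\bibitem[van den Berg(2011)]{vdB11}
van den Berg, J., 2011. Sharpness of the percolation transition in the two-dimensional contact process. Ann. Appl. Probab. 21, 374--395.

\bibitem[Bessonov and Durrett(2017)]{BD17}
Bessonov, M., Durrett, R., 2017. Phase transitions for a planar quadratic contact process. Adv. Appl. Math. 87, 82--107.

\bibitem[Bezuidenhout and Gray(1994)]{BG94}
Bezuidenhout, C., Gray, L., 1994. Critical attractive spin systems. Ann. Probab. 22, 1160--1194.

\bibitem[Bezuidenhout and Grimmett(1990)]{BGr90}
Bezuidenhout, C., Grimmett, G., 1990. The critical contact process dies out. Ann. Probab. 18, 1462--1482.

\bibitem[Bollob\'as and Riordan(2006)]{BR06}
Bollob\'as, B., Riordan, O., 2006. The critical probability for random Voronoi percolation in the plane is 1/2. Probab. Theory Related Fields 136, 417--468.

\bibitem[Bramson and Gray(1991)]{BG91}
Bramson, M., Gray, L., 1991. A useful renormalization argument. In: Random Walks, Brownian Motion, and Interacting Particle Systems. Birkh\"auser, pp. 113--152.

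\bibitem[Chen(1992)]{C92}
Chen, H.-N., 1992. On the stability of a population growth model with sexual reproduction on $\ZZ^2$. Ann. Probab. 20, 232--285.

\bibitem[Dirr et~al.(2010)]{DDGHS10}
Dirr, N., Dondl, P.W., Grimmett, G.R., Holroyd, A.E., Scheutzow, M., 2010. Lipschitz percolation. Electron. Commun. Probab. 15, 14--21.

\bibitem[Durrett(1980)]{D80}
Durrett, R., 1980. On the growth of one dimensional contact processes. Ann. Probab. 8, 890--907.

\bibitem[Durrett and Gray(1985)]{DG85}
Durrett, R., Gray, L., 1985. Some peculiar properties of a particle system with sexual reproduction. Unpublished manuscript.

\bibitem[Durrett and Griffeath(1983)]{DGr83}
Durrett, R., Griffeath, D., 1983. Supercritical contact processes on $\ZZ$. Ann. Probab. 11, 1--15.

\bibitem[Friedgut and Kalai(1996)]{FK96}
Friedgut, E., Kalai, G., 1996. Every monotone graph property has a sharp threshold. Proc. Amer. Math. Soc. 124, 2993--3002.

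\bibitem[Georgii et~al.(2001)]{GHM01}
Georgii, H.-O., H\"aggstr\"om, O., Maes, C., 2001. The random geometry of equilibrium phases. In: Phase Transitions and Critical Phenomena, vol. 18. Academic Press, pp. 1--142.

\bibitem[Gray(1986)]{G86}
Gray, L., 1986. Duality for general attractive spin systems with applications in one dimension. Ann. Probab. 14, 371--396.

\bibitem[Hartarsky(2022)]{H22}
Hartarsky, I., 2022. Bootstrap percolation, probabilistic cellular automata and sharpness. J. Stat. Phys. 187, 21.

\bibitem[Liggett(1999)]{L99}
Liggett, T.M., 1999. Stochastic Interacting Systems: Contact, Voter and Exclusion Processes. Springer.

\bibitem[Liggett et~al.(1997)]{LSS97}
Liggett, T.M., Schonmann, R.H., Stacey, A.M., 1997. Domination by product measures. Ann. Probab. 25, 71--95.

\bibitem[Liu et~al.(2007)]{LGE07}
Liu, D.-J., Guo, X., Evans, J.W., 2007. Quadratic contact process: phase separation with interface-orientation-dependent equistability. Phys. Rev. Lett. 98, 050601.

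\bibitem[Swart et~al.(2022)]{SST22}
Swart, J.M., Szab\'o, R., Toninelli, C., 2022. Peierls bounds from Toom contours. arXiv:2202.10999.

\bibitem[Toom(1980)]{T80}
Toom, A.L., 1980. Stable and attractive trajectories in multicomponent systems. In: Multicomponent Random Systems. Dekker, pp. 549--575.

\end{thebibliography}
\end{document}
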